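\documentclass{amsart}
\usepackage{amsmath,amssymb,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}{Corollary}[theorem]
\numberwithin{equation}{section}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\fpr}{fpr}
\DeclareMathOperator{\tr}{tr}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Lo}{\mathscr{L}}
\newcommand{\fp}{\mathfrak{p}}
\renewcommand{\Re}{\mathfrak{Re}}

\begin{document}

\title[Dimension-free Brauer induction]{Dimension-free Brauer induction and the Chebotarev Density Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a set of primes which is equidistributed with respect to Hecke characters is also equidistributed with respect to Artin characters, at a rate independent of the Galois group. The rate is best possible up to a constant. As a consequence, a zero-free half-plane yields a Chebotarev density theorem in terms of root conductors, without Artin's holomorphy conjecture. The main tool is a version of Brauer's induction theorem in which neither the order of the group nor the degree of the character appears. It comes from bounding the character ratios of a primitive linear group by fixed point ratios.
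\end{abstract}

\maketitle

\section{Introduction}

Fix a Galois extension $L/K$ of number fields, with group $G$. Write $\E f$ for the mean of a class function $f$ on $G$, and set
\[
\psi(x,f)=\sum_{N\fp^m\le x} f(\sigma_\fp^m)\log N\fp .
\]
Here $\fp$ runs over the prime ideals of $K$ and $\sigma_\fp$ is the Artin symbol. If $\fp$ ramifies, $f$ is averaged over the corresponding coset of the inertia group. Chebotarev's theorem says that $\psi(x,f)=(\E f+o(1))x$, and in applications one needs to know how large $x$ has to be.

Let $d_L$ be the absolute discriminant of $L$. Lagarias, Montgomery, and Odlyzko \cite{LMO} found a prime of norm $\ll d_L^{B}$ in every conjugacy class, and Kadiri, Ng, and Wong \cite{KNW} obtained $B=16$. Smaller exponents for many groups are given in \cite{TZ,CLZ}. The Riemann Hypothesis for $\zeta_L(s)$ gives the bound $O((\log d_L)^2)$ \cite{LO}. In 2026, OpenAI \cite{OA} announced a fixed zero-free half-plane for Dirichlet $L$-functions. An extension to all Dedekind zeta functions is in \cite[Theorem 17.1]{Li1}, and the resulting Chebotarev theorem is in \cite{FSW}.

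A bound in terms of $\log d_L$ grows with $|G|$. Murty, Murty, and Saradha \cite{MMS} and Bella\"iche \cite{Be} obtained bounds that depend only on the degrees and conductors of the constituents of $f$. For this they assumed Artin's holomorphy conjecture as well as the Riemann Hypothesis. Substitutes for Artin's conjecture, for most fields with a fixed group $G$, were developed in \cite{LTZ,LOS}. We ask how much Hecke characters alone determine when $G$ is not fixed.

For a character $\phi$, put $\phi^\circ=\phi/\phi(1)$. For a probability measure $\mu$ on a finite group $G$, define
\[
\Delta(\mu)=\max_{\chi}|\mu(\chi^\circ)-\E\chi^\circ|,\qquad
\Delta_1(\mu)=\max_{\phi}|\mu(\phi^\circ)-\E\phi^\circ|,
\]
where $\chi$ runs over the irreducible characters, and $\phi$ over the characters induced from linear characters of subgroups. If $\mu$ records the Artin symbols of any finite set of primes, then $\Delta$ measures sums of Artin characters, while $\Delta_1$ measures sums of Hecke characters of intermediate fields. If $\mu$ is invariant under conjugation, $\Delta(\mu)$ is also the largest modulus of a non-trivial eigenvalue of the associated random walk. Brauer's theorem gives $\Delta\ll_G\Delta_1$. Our main result removes the dependence on $G$. Throughout, $c$ and $C$ denote positive absolute constants, which may change from one occurrence to the next.

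\begin{theorem}\label{main}
For every finite group $G$ and every probability measure $\mu$ on $G$,
\[
\Delta_1(\mu)\le\Delta(\mu)\le C\exp\Big(-c\sqrt{\log(1/\Delta_1(\mu))}\Big).
\]
If $G$ is solvable, then $\Delta(\mu)\le C\Delta_1(\mu)^c$. In general the bound is optimal apart from the constants: there is a sequence of pairs $(G,\mu)$ with $0<\Delta_1(\mu)\to0$ and $\Delta(\mu)\ge\exp(-C\sqrt{\log(1/\Delta_1(\mu))})$.
\end{theorem}

We deduce this from an induction theorem which also controls conductors. Call a character \emph{monomial} if it is a sum of characters induced from linear characters of subgroups. Equivalently, its representation has a basis which the group permutes up to scalars. Products of monomial characters are therefore monomial. Let $\mathcal M(\chi,M)$ be the set of functions $\sum_j a_j\phi_j^\circ$, with $a_j\in\mathbb C$ and $\phi_j$ monomial, such that
\begin{equation}\label{defM}
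\sum_j|a_j|\le M\quad\text{and}\quad
\sum_j|a_j|\big(1-\Re\,\phi_j^\circ(g)\big)\le M\big(1-\Re\,\chi^\circ(g)\big)\ \text{ for all } g\in G.
\end{equation}

\begin{theorem}\label{brauer}
Let $\chi$ be an irreducible character of a finite group $G$, let $0<\eta\le\frac12$, and put $M=\exp(C\log^2(1/\eta))$. There are $u,v\in\mathcal M(\chi,M)$, with $v$ real, such that
\[
|\chi^\circ-u|\le v\ \text{ on } G\qquad\text{and}\qquad \E v\le\eta .
\]
If $G$ is solvable, one may take $M=\eta^{-C}$.
\end{theorem}

For a character $\chi$ of the Galois group, let $q_\chi=d_K^{\chi(1)}N\mathfrak f(\chi)$, where $\mathfrak f(\chi)$ is the Artin conductor.

\begin{theorem}\label{pnt}
Let $\frac12\le\theta<1$ and $0<\varepsilon\le\frac{1-\theta}2$. Suppose that $\zeta_L(s)\ne0$ for $\Re(s)>\theta$. For every character $\chi$ of $G$ and every $x\ge2$,
\[
\psi(x,\chi)=x\,\E\chi+O_\varepsilon\Big(x^{\theta+\varepsilon}\log q_\chi+\chi(1)\,x\exp\big(-c\sqrt{\varepsilon\log x}\big)\Big).
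\]
If $G$ is solvable, the last term may be replaced by $\chi(1)x^{1-c\varepsilon}$.
\end{theorem}

Thus a non-trivial irreducible $\chi$ shows cancellation once $x$ exceeds a fixed power of the logarithm of $q_\chi^{1/\chi(1)}$, however large $\chi(1)$ and $|G|$ may be. This leads to a bound for the least prime ideal.

\begin{corollary}\label{least}
Keep the hypotheses of Theorem \ref{pnt}. Let $f$ be a real class function with $\E f=1$, and put $\lambda=\sum_\chi|\langle f,\chi\rangle|\chi(1)$, the sum being over the irreducible characters. Some unramified prime $\fp$ of degree one satisfies $f(\sigma_\fp)>0$ and
\[
N\fp\ll_\varepsilon\Big(\exp(C\log^2 2\lambda)\Big(1+\frac{\log d_L}{|G|}\Big)\Big)^{1/(1-\theta-\varepsilon)} .
\]
\end{corollary}

\noindent{\it Remarks}. (i) Preprints of December 2026 announce proofs of the Riemann Hypothesis for all Dedekind zeta functions and of Artin's conjecture; see \cite{Li2,AH}, the first of which builds on work of Alp\"oge and of OpenAI. We have neither checked nor used these proofs. If they are correct, the bounds of \cite{MMS,Be} become unconditional and supersede Theorem \ref{pnt} and Corollary \ref{least}. They do not give Theorems \ref{main} and \ref{brauer}, which concern arbitrary groups and arbitrary measures. We do not improve on the bound $(\log d_L)^2$ for a single conjugacy class.\\
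(ii) Our proofs use the classification of finite simple groups and the character bounds of Larsen and Tiep \cite{LT} and of M\"uller and Schlage-Puchta \cite{MS}. The analysis of a primitive group through its generalised Fitting subgroup is standard in work on Jordan's theorem (see \cite{Co}). Gluck and Magaard \cite{GM} bounded fixed point ratios by character ratios. We need an inequality in the opposite direction, which is Lemma \ref{majorant}.

\section{Brauer induction via fixed point ratios}

We shall attach a number $w\ge0$ to each primitive character $\chi$. When $w$ is large, $|\chi^\circ|$ has a monomial majorant with small mean. When $w$ is small, $\chi$ has a short exact expansion in monomial characters. We use twice the elementary fact that for each $z_0<1$ there is $\gamma>0$ with
\begin{equation}\label{elem}
2z-z^2\le z^{\gamma}\qquad(0\le z\le z_0).
\end{equation}

\subsection{Character ratios of quasisimple groups}

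We first record the results that we borrow.

\begin{lemma}\label{known}
Let $Q$ be a quasisimple group of Lie type, of untwisted rank $l$ over $\mathbb F_q$, and let $\tau$ be a non-trivial irreducible character of $Q$.
\begin{itemize}
\item[(a)] $\log|Q|\ll l^2\log q$ and $\tau(1)\ge q^{cl}$, and $Q/Z(Q)$ has at most $q^{Cl}$ conjugacy classes \cite{LS,LP}.
\item[(b)] $|\tau^\circ(h)|\le\tau(1)^{-c\log|h^Q|/\log|Q|}$ for all $h\in Q$ \cite[Theorem 1]{LT}.
\end{itemize}
Furthermore:
\begin{itemize}
\item[(c)] In a classical group on $\mathbb F^n$, the pointwise stabiliser of a subspace of dimension $d\le\frac{n-3}2$ has an orbit of size at least $|\mathbb F|^{n-d-2}$ through each vector outside that subspace \cite[Lemma 2.4]{LT}.
\item[(d)] Let $n$ be large, let $a\in S_n$, and let $f$ be the larger of $1$ and the number of fixed points of $a$. Every irreducible character $\chi$ of $S_n$ satisfies $|\chi^\circ(a)|\le\chi(1)^{-c\log(n/f)/\log n}$ \cite[Theorem 1]{MS}.
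\end{itemize}
\end{lemma}

Now let $Q$ be any finite quasisimple group, let $T=Q/Z(Q)$, and let $\varrho$ be a faithful irreducible unitary representation of $Q$ with character $\tau$. Recall that $\Aut Q$ embeds in $\Aut T$. If $a\in\Aut Q$ fixes $\tau$, there is a unitary operator $U$, unique up to a scalar, with $U\varrho(y)U^{-1}=\varrho(a(y))$. Put $r(a)=|\tr U|/\tau(1)$. For every subgroup $Y$ of $Q$,
\begin{equation}\label{comm}
r(a)^2\le\E_{y\in Y}\,\tau^\circ\big(a(y)y^{-1}\big).
\end{equation}
Indeed, in the normalised Hilbert--Schmidt inner product, the right side is the squared norm of the projection of $U^{-1}$ onto the commutant of $\varrho(Y)$. This commutant contains the identity.

\begin{lemma}\label{simple}
There are a number $w\ge1$ and a finite set $\Omega$, acted on by $\Aut T$, with the following properties. Here $\fpr(a)$ is the proportion of $\Omega$ fixed by $a$.
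\begin{itemize}
\item[(i)] $\tau(1)\ge e^{cw}$.
\item[(ii)] $\E_{t\in T}\fpr(t)\le e^{-cw}$.
\item[(iii)] $r(a)\le\max(\fpr(a),e^{-w})^c$ for every $a\in\Aut Q$ fixing $\tau$.
\item[(iv)] Either $\log|T|\le Cw^2$, or $Q=A_n$ with $n\ge7$ and $\tau$ extends to a character $\pi_+-\pi_-$ of $S_n$, where $\pi_\pm$ are permutation characters and $\log(\pi_+(1)+\pi_-(1))\le Cw^2$.
\end{itemize}
\end{lemma}

\begin{proof}
In (iii) we may assume $a\ne1$. Then $U$ is not scalar, so $r(a)<1$. Any finite list of groups $T$ is therefore covered by $w=1$ and the regular action of $\Aut T$. By the classification, it remains to consider large groups of Lie type and large alternating groups.

\smallskip\noindent{\bf 1. Groups of Lie type.} Take $w=l\log q$. Lemma \ref{known}(a) gives (i) and (iv). It also shows that proper subgroups of $T$ have index at least $q^{cl}$. Thus (ii) holds whenever $T$ has no fixed point on $\Omega$.

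Let $X=[T:C_T(a)]\ge q^{cl}$. We claim that
\begin{equation}\label{rX}
r(a)\le X^{-c/l}.
\end{equation}
If the image of $h\in Q$ has $k$ conjugates in $T$, then $|\tau^\circ(h)|\le k^{-c/l}$ by Lemma \ref{known}(a), (b). There are at most $q^{Cl}$ classes in $T$, and the non-trivial ones have size at least $q^{cl}$. So for each $k\ge1$, at most $k^{C}$ elements of $T$ lie in classes of size at most $k$. As $y$ runs over $Q$, the image of $a(y)y^{-1}$ is uniformly distributed on $X$ elements of $T$. Taking $k=X^{1/2C}$, we see that $|\tau^\circ(a(y)y^{-1})|\le z:=X^{-c/l}$ outside a proportion $X^{-1/2}\le z$ of the $y$. Hence $r(a)^2\le2z-z^2$ by \eqref{comm}. Since $z$ is bounded away from $1$, \eqref{elem} gives \eqref{rX}.

If $l$ is bounded, \eqref{rX} gives $r(a)\le e^{-cw}$, and we take the regular action of $\Aut T$. Otherwise $T$ is classical. Its natural module $V$ has large dimension $n\asymp l$ over a field $\mathbb F$ of size $q_1\in\{q,q^2\}$. The automorphism $a$ is induced by a semilinear bijection $A\colon V\to V$ or, in the linear case, $A\colon V\to V^*$ \cite[\S2.1]{KL}. Let $\Omega$ consist of the lines and hyperplanes of $V$. Let $I$ be the full isometry group, which is $\mathrm{GL}(V)$ in the linear case. Its image in $\Aut T$ contains $T$ with index at most $2q_1$. So the probability $\varpi$ that the image of a random $y\in I$ commutes with $a$ satisfies
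\begin{equation}\label{prob}
\varpi\ge(2q_1X)^{-1}.
\end{equation}

Suppose that $A\colon V\to V^*$. A commuting $y$ preserves the non-degenerate form $(v,v')\mapsto(Av')(v)$ up to a scalar. Once this scalar and the images of $i-1$ basis vectors are known, the image of the next one satisfies $i-1$ independent linear equations. Hence $\varpi\le4q^{1+n(n+1)/2-n^2}$. By \eqref{rX} and \eqref{prob}, $r(a)\le e^{-cw}$.

Suppose that $A\colon V\to V$. Choose $v_1,\dots,v_s$ such that $v_1,Av_1,\dots,v_s,Av_s$ are linearly independent, with $s$ maximal subject to $s\le n/10$. A commuting $y$ satisfies $yAv_i\in\mathbb F Ayv_i$ for each $i$. Reveal $yv_1,\dots,yv_s$, and then $yAv_1,\dots,yAv_s$ in turn. By Lemma \ref{known}(c), each of the $s$ conditions has conditional probability at most $q_1^{-n/2}$. Thus $X\ge q_1^{sn/4}$ by \eqref{prob}, and
\begin{equation}\label{rs}
r(a)\le q_1^{-cs}.
\end{equation}
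If $s=\lfloor n/10\rfloor$, this proves (iii). Otherwise let $V_0$ be the span of the $2s$ vectors, and let $V_1$ be a complement. By maximality, $Av\in V_0+\mathbb Fv$ for all $v\in V_1$. So $A$, followed by the projection to $V_1$, is an additive map of $V_1$ sending each line into itself. It is therefore a scalar $\nu$. As $|V_1|>|V_0|$, we have $\nu\ne0$, which forces $A$ to be linear. Now $(A-\nu)V_1\subseteq V_0$, so $\dim\ker(A-\nu)\ge n-4s$, and the same holds for the transpose. Hence $\fpr(a)\ge q_1^{-5s}$, and (iii) follows from \eqref{rs}.

\smallskip\noindent{\bf 2. Alternating groups.} Let $T=A_n$ with $n$ large, so that $\Aut T=S_n$. We need two lower bounds for degrees. If $\chi^\lambda$ is the character of $S_n$ attached to a partition $\lambda$, and $k=n-\max(\lambda_1,\lambda_1')$, then
\begin{equation}\label{deg}
\chi^\lambda(1)\ge2^{\min(k,\,n/2-1)}.
\end{equation}
To see this, fill the antidiagonals of the diagram one after another, each in any order. If there are $t$ antidiagonals, this gives at least $2^{n-t}$ standard tableaux, and $t\le\max(n-k,n/2+1)$.

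Next suppose that $Q=2.A_n$. Given disjoint sets of six letters, let $Q_i$ be the preimages in $Q$ of the alternating groups on them. These are commuting copies of the quasisimple group $2.A_6$. Each irreducible constituent of $\tau$ on their product is a tensor product of faithful irreducible characters. In particular $\tau(1)\ge2^{\lfloor n/6\rfloor}$.

In all cases $\tau(1)\ge n-1$. Put
\[
j=\min\Big(\Big\lceil\frac{\log\tau(1)}{\log n}\Big\rceil,\lceil\sqrt n\,\rceil\Big),\qquad w=j\log n,\qquad\Omega=\{1,\dots,n\}^j .
\]
Then $w\le3\log\tau(1)$, which is (i). There are at most $j^j$ orbits of $A_n$ on $\Omega$, which gives (ii). With $f$ as in Lemma \ref{known}(d), (iii) reads
\begin{equation}\label{goal}
r(a)\le(f/n)^{cj}.
\end{equation}
If $\tau$ extends to $S_n$, this follows from Lemma \ref{known}(d).

If $\tau$ is one of the two constituents of $\chi^\lambda$ on $A_n$, where $\lambda=\lambda'$, then $a\in A_n$. We have $\tau(a)=\chi^\lambda(a)/2$, so that Lemma \ref{known}(d) applies again, unless the cycle lengths of $a$ are the diagonal hook lengths $h_1,\dots,h_t$ of $\lambda$. In that case $|\tau(a)|\le\sqrt{h_1\cdots h_t}\le n^{\sqrt n}$ \cite[\S2.5]{JK}, and \eqref{deg} gives $r(a)\le e^{-w}$.

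Let $Q=2.A_n$, let $a$ move $s$ letters, and put $m=\lceil s/50\rceil$. There are triples $B_1,\dots,B_m$ with $aB_i\ne B_i$ such that the sets $B_i\cup aB_i$ are disjoint. Indeed, at each step the earlier sets and their preimages under $a$ exclude fewer than $s/4$ letters. Among the other letters we pick a moved letter $b$, and two more different from $b$ and $ab$. Enlarge the sets $B_i\cup aB_i$ to disjoint sets of six letters, and define $Q_i$ as above. Let $y_i\in Q_i$ be the lift of order $3$ of a $3$-cycle on $B_i$. For $y=\prod y_i^{k_i}$, the element $a(y)y^{-1}$ is the product of the elements $a(y_i)^{k_i}y_i^{-k_i}\in Q_i$, which are non-central when $3\nmid k_i$. Let $\kappa_0<1$ bound the faithful irreducible character ratios of $2.A_6$ off its centre. Then \eqref{comm}, with $Y=\langle y_1,\dots,y_m\rangle$, gives
\[
r(a)^2\le\Big(\frac{1+2\kappa_0}3\Big)^m\le e^{-cs}.
\]
Treating $s\le n/2$ and $s>n/2$ separately, we see that $e^{-s}\le(f/n)^j$. This proves \eqref{goal}.

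Finally we check (iv). If $j=\lceil\sqrt n\,\rceil$, then $\log|T|\le w^2$. Otherwise $\tau(1)\le e^w\le n^{\sqrt n}$. By the two degree bounds, $Q=A_n$ and $\tau$ is the restriction of some $\chi^\lambda$ with $\lambda_1=n-k$ and $k\le2w$. The Jacobi--Trudi formula writes $\chi^\lambda$ as a signed sum of at most $(k+1)!$ permutation characters, whose point stabilisers contain $S_{n-k}$. Their total degree is at most $(k+1)!\,n^k\le n^{2k}\le\exp(4w^2)$.
\end{proof}

\subsection{Primitive linear groups}

In this subsection $\chi$ is a faithful irreducible character of $G$ which is not induced from a proper subgroup. Let it be afforded by a unitary representation $\varrho$ on $W$. By Clifford's theorem, every normal subgroup acts isotypically. So every abelian normal subgroup lies in the cyclic centre $Z$ of $G$.

Let $F$ be the Fitting subgroup of $G$. If $F$ had class at least $3$, the last but one non-trivial term of its lower central series would be abelian and non-central. Hence $F/Z$ is abelian. Let $Q_1,\dots,Q_m$ be the components of $G$, and let $T_i=Q_i/Z(Q_i)$. The generalised Fitting subgroup $F^*=FQ_1\cdots Q_m$ is a central product, and $C_G(F^*)=Z(F^*)=Z$. We may write
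\[
W=W'\otimes W_0\otimes W_1\otimes\dots\otimes W_m .
\]
Here $F^*$ acts trivially on $W'$, while $W_0,W_1,\dots,W_m$ carry faithful irreducible representations $\varrho_i$ of $F,Q_1,\dots,Q_m$, with characters $\tau_i$.

Choose one component $Q_i$ from each $G$-orbit and apply Lemma \ref{simple} to it. Induce the resulting $N_G(Q_i)$-set to $G$. This provides $w_i$ and $\Omega_i$ for every $i\ge1$, in such a way that $G$ acts on the disjoint union of the $\Omega_i$. Put
\[
w_0=\log\tau_0(1),\qquad w=w_0+w_1+\dots+w_m .
\]

\begin{lemma}\label{majorant}
There is an absolute constant $\kappa\in(0,1]$ with the following property. Some convex combination $\Phi$ of normalised monomial characters of $G$ is non-negative and satisfies
\[
|\chi^\circ|\le\Phi^\kappa\ \text{ on } G\qquad\text{and}\qquad\E\Phi\le e^{-\kappa w}.
\]
\end{lemma}

\begin{proof}
Let $g\in G$. It permutes the indices $1,\dots,m$, and we let it fix $0$. Choose unitary maps $U_i\colon W_i\to W_{g(i)}$ with $U_i\varrho_i(y)U_i^{-1}=\varrho_{g(i)}(gyg^{-1})$. By Schur's lemma, $\varrho(g)$ is the tensor product of the $U_i$ and of a unitary operator on $W'$. On the factors belonging to a cycle of length $t\ge2$, the trace is that of a unitary operator on a single $W_i$. So the normalised trace there has modulus at most $\tau_i(1)^{1-t}\le\tau_i(1)^{-t/2}$. Put $\epsilon_i=e^{-w_i}$. By Lemma \ref{simple}(i) and (iii),
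\begin{equation}\label{tensor}
|\chi^\circ(g)|\le\frac{|\tr U_0|}{\tau_0(1)}
\prod_{\substack{i\ge1\\ g(i)=i}}\max(\fpr_i(g),\epsilon_i)^c\prod_{g(i)\ne i}\epsilon_i^{\,c}.
\end{equation}

Since $F/Z$ is abelian, $\tau_0$ vanishes off $Z$ and $\tau_0(1)^2=[F:Z]$ \cite[Chapter 2]{I}. So the operators $\varrho_0(y)$, with $y$ in a transversal of $Z$ in $F$, form a basis of $\operatorname{End}W_0$. Conjugation by $G$ permutes this basis up to scalars. Therefore $\phi_0(g)=|\tr U_0|^2$ is a monomial character of $G$.

Adjoin a point $*$ of mass $\epsilon_i$ to $\Omega_i$, and spread the mass $1-\epsilon_i$ uniformly over $\Omega_i$. The product measure on $\prod_{i\ge1}(\Omega_i\cup\{*\})$ is $G$-invariant. Let $\Phi_1(g)$ be the measure of the set of fixed points of $g$. Splitting into orbits shows that $\Phi_1$ is a convex combination of normalised permutation characters. We take $\Phi=\phi_0^\circ\Phi_1$. Counting only the points which equal $*$ at every moved index, we get
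\[
\Phi_1(g)\ge\prod_{\substack{i\ge1\\ g(i)=i}}\big(\epsilon_i+(1-\epsilon_i)\fpr_i(g)\big)\prod_{g(i)\ne i}\epsilon_i .
\]
Together with \eqref{tensor}, this gives $|\chi^\circ|\le\Phi^\kappa$.

The mean of a character cannot decrease on restriction to a subgroup. Hence
\[
\E_G\Phi\le\E_{F^*}\Phi=e^{-2w_0}\prod_{i=1}^m\big(\epsilon_i+(1-\epsilon_i)\E_{T_i}\fpr_i\big).
\]
By Lemma \ref{simple}(ii), the $i$th factor is at most $2z-z^2$ with $z=e^{-cw_i}\le e^{-c}$. Now apply \eqref{elem}.
\end{proof}

By the \emph{length} of an expansion $\sum b_j\phi_j$ in monomial characters we mean $\sum|b_j|\phi_j(1)$. Lengths multiply when expansions are multiplied.

\begin{lemma}\label{exact}
There is an expansion $\chi=\sum b_j\phi_j$ in monomial characters, of length at most $\exp(Cw^2)$, such that $\phi_j^\circ=\chi^\circ$ on $Z$ for every $j$. If $G$ is solvable, the length is at most $e^{7w}$.
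\end{lemma}

\begin{proof}
Let $N$ be the product of the components for which the first alternative in Lemma \ref{simple}(iv) fails. It is a normal subgroup and a direct product of alternating groups. Consider an orbit of $t$ such components, each isomorphic to $A_n$. Conjugation gives a homomorphism $G\to S_n\wr S_t$. Let this wreath product act on the $t$th tensor power of the representation with character $\pi_+-\pi_-$. The trace of an element is the product, over the cycles of its image in $S_t$, of the values of $\pi_+-\pi_-$ at the cycle products.

Let $V_+$ and $V_-$ afford $\pi_+$ and $\pi_-$, and declare them even and odd respectively. Let $S_t$ act on $(V_+\oplus V_-)^{\otimes t}$ with a sign for each interchange of two odd factors. The trace on the even part minus the trace on the odd part is given by the same product over cycles. Both parts are monomial representations, and their total degree is $(\pi_+(1)+\pi_-(1))^t$.

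Multiplying over the orbits, we obtain a character $\tilde\tau$ of $G/Z$ which extends the irreducible constituent of $\chi$ on $N$. It has an expansion in monomial characters of $G/Z$ of length at most $\exp(C\sum w_i^2)$. By Gallagher's theorem \cite[Corollary 6.17]{I}, $\chi=\tilde\tau\beta$ for an irreducible character $\beta$ of $G/N$.

The group $S=NZ$ acts in $\beta$ through a linear character $\omega$, which equals $\chi^\circ$ on $Z$. For $g\in G$, put $H_g=\langle g\rangle S$. As $H_g/N$ is abelian, $\omega$ has $[H_g:S]$ extensions $\xi$ to linear characters of $H_g$. The function $\beta(g)\E_\xi\,\overline{\xi(g)}\,\xi$ equals $\beta$ on $gS$ and vanishes on the rest of $H_g$. Extend it by zero, sum over the cosets of $S$, and average under conjugation. This gives
\[
\beta=\sum_{g\in G/S}\beta(g)\,\E_\xi\,\overline{\xi(g)}\,\big(\Ind_{H_g}^G\xi\big)^\circ .
\]
The length of this expansion is $\sum_{g\in G/S}|\beta(g)|\le[G:S]$, by the Cauchy--Schwarz inequality.

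It remains to bound $[G:S]=[G:Z]/|N|$. The subgroup $G_0$ normalising every component has index at most $m!\le\exp(w^2)$. The group $G_0/Z$ embeds in $\mathcal A\times\prod\Aut T_i$, where $\mathcal A$ is the group of automorphisms of $F$ which are trivial on $Z$. Since $F/Z$ has order $e^{2w_0}$, it is generated by at most $3w_0$ elements. So
\[
|\mathcal A|\le|\Aut(F/Z)|\,|\operatorname{Hom}(F/Z,Z)|\le\exp(Cw_0^2).
\]
If $Q_i\le N$, then $|\Aut T_i|=2|Q_i|$. Otherwise $|\Aut T_i|\le|T_i|^2\le\exp(Cw_i^2)$, because finite simple groups are generated by two elements. Hence $[G:S]\le\exp(Cw^2)$.

If $G$ is solvable, then $m=0$ and $F/Z$ is the Fitting subgroup of $G/Z$. By the theorems of Gasch\"utz and of P\'alfy and Wolf \cite[Theorems 1.12 and 3.5]{MW}, the order of a solvable group is at most that of its Fitting subgroup raised to the power $13/4$. Thus $[G:Z]\le e^{13w/2}$.
\end{proof}

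\subsection{Arbitrary finite groups}

\begin{proof}[Proof of Theorem \ref{brauer}]
Write $\chi=\Ind_H^G\chi_1$ with $\chi_1$ primitive. For a function on $H$, extend by zero and average under conjugation by $G$. This operation sends $\phi^\circ$ to $(\Ind_H^G\phi)^\circ$, preserves the inequality $|\chi_1^\circ-u|\le v$, and divides means by $[G:H]$. It also maps $\mathcal M(\chi_1,M)$ into $\mathcal M(\chi,M)$: after extension by zero, the second condition in \eqref{defM} holds off $H$ because of the first. Passing to $H/\ker\chi_1$, we may therefore assume that $\chi$ is faithful and primitive. Let $w$, $\kappa$, and $\Phi$ be as above.

\smallskip\noindent{\bf 1. Large case: $w>2\kappa^{-2}\log(2/\eta)$.} Take
\[
u=0,\qquad v=\frac\eta2+\Big(\frac2\eta\Big)^{1/\kappa}\Phi .
\]
If $|\chi^\circ(g)|>\eta/2$, then $v(g)>1$ by Lemma \ref{majorant}. So $|\chi^\circ|\le v$ everywhere. Also $\E v\le\eta/2+(\eta/2)^{1/\kappa}\le\eta$. Finally,
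\[
1-\Phi\le1-|\chi^\circ|^{1/\kappa}\le\kappa^{-1}(1-\Re\,\chi^\circ),
\]
so $v\in\mathcal M(\chi,\eta^{-C})$.

\smallskip\noindent{\bf 2. Small case: $w\le2\kappa^{-2}\log(2/\eta)$.} Take $u=\chi^\circ$ and $v=0$. Let $B$ be the length of the expansion in Lemma \ref{exact}. Then $\chi^\circ=\sum a_j\phi_j^\circ$ with $\sum|a_j|=B/\chi(1)$. It suffices to check \eqref{defM} with $M=16B$, and this is clear for $g\in Z$.

For $g\notin Z$ we use the lemma of Frobenius behind Jordan's theorem: in a finite unitary group, elements at operator distance less than $\frac12$ from the identity commute \cite[Chapter 14]{I}. The conjugates of $g$ do not generate an abelian group, so $\|\varrho(g)-1\|\ge\frac12$. Hence $1-\Re\,\chi^\circ(g)\ge1/(8\chi(1))$, while the sum to be bounded is at most $2B/\chi(1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Each $\phi^\circ$ is a convex combination of normalised irreducible characters, so $\Delta_1\le\Delta$. With $u$ and $v$ as in Theorem \ref{brauer},
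\begin{equation}\label{transfer}
|\mu(\chi^\circ)-\E\chi^\circ|\le|\mu(u)-\E u|+|\mu(v)-\E v|+2\E v\le2M\Delta_1+2\eta .
\end{equation}
We may assume that $\Delta_1$ is small. Choosing $\eta$ so that $M=\Delta_1^{-1/2}$ proves both upper bounds. (If $\Delta_1=0$, let $\eta\to0$.)

For the last assertion, let $G=\mathrm{Sp}_{2n}(5)$ with $n$ large. Let $g$ be a Singer element, that is, a generator of a cyclic maximal torus of order $5^n+1$. This torus is the centraliser of both $g$ and $-g$, so their classes have density $\delta=(5^n+1)^{-1}$. Starting from the uniform measure, move all the mass of the class of $-g$ to the class of $g$. Call the result $\mu$.

A Weil character $\omega$ of $G$ has degree $5^n$. On the non-central elements of the torus it equals minus the quadratic character of the torus \cite[\S4]{Ge}. Since $(5^n+1)/2$ is odd, $\omega(g)=1$ and $\omega(-g)=-1$. Hence $\Delta(\mu)\ge2\delta5^{-n}\ge5^{-2n}$.

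Now let $\phi=\Ind_H^G\xi$ with $\xi$ linear. As $G$ is perfect, $\mu(\phi^\circ)=\E\phi^\circ$ unless $H$ is a proper subgroup containing a conjugate of $\pm g$. In that case $H\langle-1\rangle$ is a proper subgroup containing a Singer element. By Bereczky's theorem \cite{Ber}, it lies in a subgroup of field extension type, namely $\mathrm{Sp}_{2n/k}(5^k).k$ with $k$ prime or $\mathrm{GU}_n(5).2$. So $[G:H]\ge5^{cn^2}$. Since $|\phi^\circ(\pm g)|\le|H|/(\delta|G|)$, we obtain $\Delta_1(\mu)\le2\cdot5^{-cn^2}$. Finally, $\Delta_1(\mu)>0$ because $\Delta(\mu)>0$.
\end{proof}

\section{The least prime ideal}

We return to $L/K$ and assume the hypotheses of Theorem \ref{pnt}. Write $n_K=[K:\mathbb Q]$ and
\[
\Lo=1+\frac{\log d_L}{|G|},\qquad \Lo_\phi=1+\frac{\log q_\phi}{\phi(1)} .
\]
Minkowski's bound gives $n_K\ll\Lo_\phi$. If $G_0\supseteq G_1\supseteq\cdots$ are the ramification groups at a prime above $\fp$, the exponent of $\fp$ in $\mathfrak f(\phi)$ is $|G_0|^{-1}\sum_{i\ge0}\sum_{g\in G_i}(\phi(1)-\phi(g))$. Hence there are weights $\nu(g)\ge0$, independent of $\phi$, such that
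\begin{equation}\label{cond}
\Lo_\phi=1+\log d_K+\sum_{g\ne1}\nu(g)\big(1-\Re\,\phi^\circ(g)\big).
\end{equation}
For the regular character this equals $\Lo$, so $\Lo_\phi\le2\Lo$ for every $\phi$. Moreover, \eqref{defM} and \eqref{cond} give
\begin{equation}\label{condsum}
\sum_j|a_j|\Lo_{\phi_j}\le M\Lo_\chi .
\end{equation}
The only analytic input is the following standard estimate.

\begin{lemma}\label{hecke}
If $\phi$ is monomial and $x\ge2$, then $\psi(x,\phi^\circ)=x\,\E\phi^\circ+O_\varepsilon(x^{\theta+\varepsilon}\Lo_\phi)$.
\end{lemma}

\begin{proof}
By linearity we may take $\phi=\Ind_H^G\xi$ with $\xi$ linear. Then $L(s,\phi)$ is a Hecke $L$-function of the field $E=L^H$, which has degree $n_E=\phi(1)n_K$. It is a factor of the Dedekind zeta function of $L^{\ker\xi}$, which divides $\zeta_L(s)$ by the Aramata--Brauer theorem. So it has no zeros with $\Re(s)>\theta$.

Put $\mathcal E(t)=\log q_\phi+n_E\log(|t|+2)$. By \cite[Lemmas 5.4 and 5.6]{LO}, there are $O(\mathcal E(t))$ non-trivial zeros $\rho$ whose ordinates are within $1$ of $t$, and the sum over these zeros satisfies
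\[
\frac{L'}{L}(s,\phi)=\sum_\rho\frac1{s-\rho}-\frac{\E\phi}{s-1}+O(\mathcal E(t))\qquad(s=\sigma+it,\ \tfrac12\le\sigma\le2).
\]
On the line $\sigma=\theta+\varepsilon/2$ this is $O_\varepsilon(\mathcal E(t))$.

Replace the sharp cutoff in $\psi(x,\phi)$ by the weight which is $1$ on $[0,x]$ and falls linearly to $0$ at $x+\sqrt x$. The coefficient at an integer $k$ has modulus at most $n_E\Lambda(k)$, so this costs $O(n_E\sqrt x\log x)$. The Mellin transform of the weight is
\[
\frac{(x+\sqrt x)^{s+1}-x^{s+1}}{\sqrt x\,s(s+1)}\ll x^\sigma\min\big(|s|^{-1},\sqrt x\,|s|^{-2}\big).
\]
Move the contour to $\sigma=\theta+\varepsilon/2$. The pole contributes $(x+O(\sqrt x))\E\phi$, and the integral is $O_\varepsilon(x^{\theta+\varepsilon/2}(\log x)^2(\log q_\phi+n_E))$. Now divide by $\phi(1)$.
\end{proof}

Let $\chi$ be irreducible, and take $u$, $v$, and $M$ from Theorem \ref{brauer}. The functional $f\mapsto\psi(x,f)$ is positive, ramified primes included. We may therefore argue as in \eqref{transfer}. By Lemma \ref{hecke} and \eqref{condsum}, for $0<\eta\le\frac12$,
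\begin{equation}\label{key}
|\psi(x,\chi^\circ)-x\,\E\chi^\circ|\le2\eta x+O_\varepsilon\big(Mx^{\theta+\varepsilon}\Lo_\chi\big).
\end{equation}

\begin{proof}[Proof of Theorem \ref{pnt}]
All the terms are additive in $\chi$, so we may assume that $\chi$ is irreducible. Apply \eqref{key} with $\varepsilon/2$ in place of $\varepsilon$. Let $\eta$ be the smaller of $\frac12$ and $\exp(-c\sqrt{\varepsilon\log x})$, or of $\frac12$ and $x^{-c\varepsilon}$ if $G$ is solvable. If $c$ is small, then $M\ll x^{\varepsilon/2}$. After multiplying by $\chi(1)$, the error is
\[
\ll_\varepsilon\eta\chi(1)x+x^{\theta+\varepsilon}(\chi(1)+\log q_\chi).
\]
Since $x^{\theta+\varepsilon}\le x^{1-\varepsilon}\ll\eta x$, the theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{least}]
We have $f=\sum_\chi\langle f,\chi\rangle\chi(1)\chi^\circ$, so $|f|\le\lambda$ and $\lambda\ge1$. Taking $\eta=1/(4\lambda)$ in \eqref{key}, we get
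\[
\psi(x,f)\ge\frac x2-O_\varepsilon\big(\exp(C\log^22\lambda)\,x^{\theta+\varepsilon}\Lo\big).
\]
The terms in which $N\fp^m$ is not a rational prime contribute $O(\lambda n_K\sqrt x)$. Each ramified prime divides the relative discriminant to a power at least $|G|/2$, so the remaining ramified terms contribute $O(\lambda\Lo)$. Hence the unramified primes of degree one make a positive contribution as soon as $x^{1-\theta-\varepsilon}$ exceeds $\exp(C\log^22\lambda)\Lo$ by a large enough factor depending on $\varepsilon$. One of these primes has $f(\sigma_\fp)>0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Be} J. Bella\"iche, \emph{Th\'eor\`eme de Chebotarev et complexit\'e de Littlewood}, Ann. Sci. \'Ec. Norm. Sup\'er. 49 (2016).

\bibitem{Ber} \'A. Bereczky, \emph{Maximal overgroups of Singer elements in classical groups}, J. Algebra 234 (2000).

\bibitem{CLZ} P. J. Cho, R. J. Lemke Oliver, and A. Zaman, \emph{The least prime with a given cycle type}, arXiv:2512.24963.

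\bibitem{Co} M. J. Collins, \emph{Bounds for finite primitive complex linear groups}, J. Algebra 319 (2008).

\bibitem{FSW} C. Frei, E. Sofos, and M. Widmer, \emph{Some applications of the quasi-Riemann hypothesis to class groups and small generators of number fields}, arXiv:2610.18491.

\bibitem{Ge} P. G\'erardin, \emph{Weil representations associated to finite fields}, J. Algebra 46 (1977).

\bibitem{GM} D. Gluck and K. Magaard, \emph{Character and fixed point ratios in finite classical groups}, Proc. London Math. Soc. 71 (1995).

\bibitem{I} I. M. Isaacs, \emph{Character theory of finite groups}, Academic Press, 1976.

\bibitem{JK} G. James and A. Kerber, \emph{The representation theory of the symmetric group}, Addison-Wesley, 1981.

\bibitem{KNW} H. Kadiri, N. Ng, and P.-J. Wong, \emph{The least prime ideal in the Chebotarev density theorem}, Proc. Amer. Math. Soc. 147 (2019).

\bibitem{KL} P. Kleidman and M. Liebeck, \emph{The subgroup structure of the finite classical groups}, Cambridge University Press, 1990.

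\bibitem{LMO} J. C. Lagarias, H. L. Montgomery, and A. M. Odlyzko, \emph{A bound for the least prime ideal in the Chebotarev density theorem}, Invent. Math. 54 (1979).

\bibitem{LO} J. C. Lagarias and A. M. Odlyzko, \emph{Effective versions of the Chebotarev density theorem}, in Algebraic number fields, Academic Press, 1977.

\bibitem{LS} V. Landazuri and G. M. Seitz, \emph{On the minimal degrees of projective representations of the finite Chevalley groups}, J. Algebra 32 (1974).

\bibitem{LT} M. Larsen and P. H. Tiep, \emph{Uniform character bounds for finite classical groups}, Ann. of Math. 200 (2024); numbering as in arXiv:2403.09046.

\bibitem{LOS} R. J. Lemke Oliver and A. Smith, \emph{Faithful Artin induction and the Chebotarev density theorem}, arXiv:2405.08383.

\bibitem{LTZ} R. J. Lemke Oliver, J. Thorner, and A. Zaman, \emph{An approximate form of Artin's holomorphy conjecture and non-vanishing of Artin $L$-functions}, Invent. Math. 235 (2024).

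\bibitem{LP} M. W. Liebeck and L. Pyber, \emph{Upper bounds for the number of conjugacy classes of a finite group}, J. Algebra 198 (1997).

\bibitem{Li1} B. Liu, \emph{Zero-free half-planes for Hecke $L$-functions over number fields and Quasi-Riemann Hypothesis}, arXiv:2610.26835.

\bibitem{Li2} B. Liu, \emph{An alternative proof of the extended Riemann hypothesis for Dedekind zeta functions}, arXiv:2612.21460.

\bibitem{MW} O. Manz and T. R. Wolf, \emph{Representations of solvable groups}, Cambridge University Press, 1993.

\bibitem{MS} T. W. M\"uller and J.-C. Schlage-Puchta, \emph{Character theory of symmetric groups, subgroup growth of Fuchsian groups, and random walks}, Adv. Math. 213 (2007).

\bibitem{MMS} M. R. Murty, V. K. Murty, and N. Saradha, \emph{Modular forms and the Chebotarev density theorem}, Amer. J. Math. 110 (1988).

\bibitem{OA} OpenAI, \emph{The Quasi-Riemann Hypothesis: a zero-free half-plane $\Re(s)>7/8$}, preprint, 2026.

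\bibitem{TZ} J. Thorner and Z. Zhang, \emph{A new bound on the relative error in the Chebotarev density theorem}, arXiv:2412.01802.

\bibitem{AH} \emph{Two alternative proofs of Artin holomorphy and the extended Riemann hypothesis, with applications}, arXiv:2612.28560.

\end{thebibliography}

\end{document}
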